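# Continuity of plurisubharmonic envelopes over an arbitrary non-Archimedean field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the plurisubharmonic envelope of a continuous metric on a semiample line bundle over a normal projective variety is continuous, over every complete non-Archimedean field. This settles a conjecture of Boucksom–Eriksson and Boucksom–Gubler–Martin. We also determine exactly which projective schemes have this property. The proof does not use resolution of singularities.

## 1. Introduction

Let $K$ be a complete non-Archimedean field, possibly trivially valued. Let $L$ be a semiample line bundle on a projective $K$-scheme $X$. The *envelope* $P(\phi)$ of a continuous metric $\phi$ on $L^{\rm an}$ is the supremum of the plurisubharmonic (psh) metrics below $\phi$. Its continuity is a basic hypothesis in non-Archimedean pluripotential theory. It was conjectured in [BE] and [BGM] to hold whenever $X$ is normal.

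**Previous results.** Continuity of envelopes was known in the following cases.

- Smooth curves (Thuillier [Thu]; see [GJKM]).
- Smooth $X$, with $K$ discretely or trivially valued of residue characteristic $0$ (Boucksom–Favre–Jonsson [BFJ], Boucksom–Jonsson [BJ]). Wu [Wu] recently extended this to geometrically unibranch $X$.
- Unibranch $X$, with $K$ trivially valued and algebraically closed (Fang–Han–Xia [FHX], who treat all numerical classes).
- Smooth $X$, with $K$ discretely valued of residue characteristic $p$, *assuming resolution of singularities*. This is due to Gubler–Jell–Künnemann–Martin [GJKM] for varieties of geometric origin in characteristic $p$, and to Fang–Gubler–Künnemann [FGK] in mixed characteristic. Some surface cases are unconditional.

We remove all conditions on the field.

**Theorem A.** *Let $K$ be any complete non-Archimedean field, $X$ a projective $K$-scheme, and $\nu:X^\nu\to X$ the normalization of $X_{\rm red}$.*

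1. *Suppose $\nu^{\rm an}$ is bijective, as it is when $X$ is normal or geometrically unibranch. Then $P(\phi)$ is continuous for every continuous metric $\phi$ on every semiample line bundle on $X$.*
2. *Conversely, if $P(\phi)$ is continuous for all continuous metrics on one ample line bundle, then $\nu^{\rm an}$ is bijective.*

Part (1) is new already for smooth varieties over $\mathbf Q_p$, $\mathbf F_p((t))$, $\mathbf C_p$, or any other densely valued field. Part (2) extends [BJ, Theorem 5.12], which concerns trivially valued fields.

Several results proved under the conjecture now hold unconditionally; see [BE, Lemma 7.30, Corollary B, Theorem D] and [BGM].

**Corollary B.** *Let $L$ be ample on a normal, geometrically reduced projective variety of dimension $n$ over any $K$. The upper semicontinuous (usc) regularization of the supremum of a bounded-above family of psh metrics on $L$ is psh. For continuous metrics $\phi,\psi$, the relative volume $\operatorname{vol}(L,\phi,\psi)$ equals the energy $\mathrm E(P(\phi),P(\psi))$. Fekete configurations for $m\phi$ equidistribute to $(dd^cP(\phi))^n/(L^n)$.*

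**Method.** Continuity of $P(\phi)$ says that finitely many sections control all others, up to a factor $e^{\varepsilon\cdot\deg}$. This is an approximate form of finiteness of integral closure over the valuation ring $K^\circ$. Lyu [Lyu] proves exact finiteness statements over such rings without regular models. He passes to an absolutely integrally closed base, takes a Noether normalization, and tests finiteness at Gauss valuations of the polynomial ring.

We borrow the Noether normalization step, though not the theorems of [Lyu]. Section 3 controls polynomials of any degree by polynomials of bounded degree, in terms of Gauss norms on small polydiscs. Section 4 transfers this to smooth varieties by Noether normalization.

Sections 5 and 6 handle singularities by a descent theorem of Fornæss–Narasimhan type [FN]. The use of polynomial hulls, Rossi's principle and norms there follows [FN] and [Wu], and the use of alterations follows [FHX]. A peak point argument replaces Wu's strictly psh functions and works over every field.

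Besides standard algebraic and Berkovich geometry [Ber], we use Scholze's approximation lemma, Robinson's completeness theorem and de Jong's alterations.

## 2. Conventions and change of field

The letter $\Omega$ denotes a variable complete, algebraically closed, nontrivially valued extension of $K$. Every Berkovich point comes from an $\Omega$-point, and we evaluate functions on $\Omega$-points. We write $\|z\|=\max_i|z_i|$.

Proper surjective morphisms and ground field extensions induce proper surjections of Berkovich spaces. So continuity and semicontinuity can be checked after such pullbacks. *Dini's lemma* means the following: if a downward directed family of usc functions on a compact space has everywhere negative infimum, then one member is everywhere negative.

A *metric* on $L$ is a function $\phi$ on $(L^\vee\smallsetminus0)^{\rm an}$ with $\phi(\lambda\xi)=\log|\lambda|+\phi(\xi)$ on $\Omega$-points. It is *bounded* if it differs from a continuous metric by a bounded function. Tensor products of bundles and metrics are written additively.

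A *Fubini–Study* (FS) metric is a finite maximum $\max_i(d^{-1}\log|s_i|+c_i)$, where $c_i\in\mathbf R$ and the $s_i\in H^0(X,dL)$ have no common zero. A metric is *psh* if it is the infimum of a downward directed family of FS metrics. By Dini's lemma, for continuous $\phi$,
$$P(\phi)=\sup\{\psi\ \text{FS}:\psi\le\phi\}=\sup\{d^{-1}\log|s|+c:\ d^{-1}\log|s|+c\le\phi\}.$$
The first family is upward directed. Thus $P(\phi)$ is bounded and lower semicontinuous, and if it is continuous, it is a uniform limit of FS metrics. We may freely replace $L$ by a multiple.

For a bounded usc metric $u$,
$$u\text{ is psh}\iff u\le P(\phi)\text{ for every continuous }\phi>u.\tag{2.1}$$
Indeed, the right side, applied to $\phi-\varepsilon$, gives $u<P(\phi)$. Compactness then gives an FS metric $\psi$ with $u<\psi\le\phi$. Hence the FS metrics $\psi>u$ are downward directed with infimum $u$. The other implication is clear.

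The *hull* of a compact set $E\subset\mathbb A:=\mathbf A^{N+1,\rm an}$ is the compact set
$$\widehat E=\{x:\ |F(x)|\le\max_E|F|\text{ for all }F\in K[z]\}.$$

After replacing $L$ by a multiple, $H^0(X,L)$ generates $L$ and all $H^0(X,dL)$ with $d\ge1$, and the resulting morphism $\kappa:X\to\mathbf P^N$ has geometrically connected fibres. Write $\kappa$ also for the induced map $L^\vee\to\mathbf A^{N+1}$. For continuous $\phi$, the set $E_\phi=\kappa(\{\phi\le0\})\cup\{0\}$ is compact.

**Lemma 2.1.** *We have $\{P(\phi)\le0\}=\kappa^{-1}(\widehat{E_\phi})$ away from the zero section. The formation of $P(\phi)$ commutes with every complete extension $K'/K$.*

*Proof.* Put $E=E_\phi$. This set is stable under scalars of absolute value $1$. So $\max_E|F|$ is the largest of the corresponding maxima for the homogeneous components of $F$, and homogeneous polynomials suffice to define $\widehat E$. For $F$ homogeneous of degree $d\geq 1$ we have $\log\max_E|F|=\sup(\log|F\circ\kappa|-d\phi)$. This gives the first claim.

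Let $p:\mathbb A_{K'}\to\mathbb A$ be the projection. The set attached to the pullback of $\phi$ is $p^{-1}E$. A metric is determined by the set where it is $\le0$. It therefore suffices to show that $p^{-1}\widehat E$ is the hull of $p^{-1}E$. It clearly contains that hull.

Conversely, let $G\in K'[z]$ satisfy $|G|<c$ on $p^{-1}E$. Since $p$ is proper, we can cover $E$ by finitely many affinoid domains $W_i$ with $|G|<c$ on each $p^{-1}W_i$. Fix Banach norms on the $\mathcal O(W_i)$. By the spectral radius formula, for large $k$ the tensor norm of $G^k$ in each $\mathcal O(W_i)\otimes_KK'$ is less than $c^k$.

Choose tensor expressions witnessing these bounds. Their scalars, together with the coefficients of $G^k$, span a finite-dimensional $K$-subspace of $K'$. Choose a basis $(\lambda_j)$ of this subspace that is orthogonal up to a factor $2$. Then $G^k=\sum\lambda_jG_j$ with $G_j\in K[z]$ and $|\lambda_j|\,\|G_j\|_{W_i}\le2c^k$ for all $i,j$. Hence $|G|^k\le2c^k$ on $p^{-1}\widehat E$. Let $k\to\infty$. ∎

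**In Sections 3–5, $K$ is algebraically closed and nontrivially valued.**

## 3. Reducing the degree on a polydisc

Let $\mathbb D$ be the closed unit Berkovich polydisc with coordinates $T_1,\dots,T_n$. Let $r\in|K^\times|$ with $r<1$. For a polynomial $F$, write $F(T+S)=\sum F^{[\alpha]}(T)S^\alpha$ and put
$$|F|_{x,r}=\max_\alpha|F^{[\alpha]}(x)|\,r^{|\alpha|}.$$
This Gauss norm is continuous in $x\in\mathbb D$. At an $\Omega$-point $x$, it is the supremum of $|F(y)|$ over $\Omega$-points $y$ with $\|y-x\|\le r$.

The first lemma bounds the coordinate functionals of $K[U]$ over $K[U^Q]$. The point is that the bound does not depend on $Q$.

**Lemma 3.1.** *Write $H\in K[U_1,\dots,U_n]$ as $\sum_{0\le\alpha_i<Q}U^\alpha G_\alpha(U^Q)$, where $U^Q=(U_1^Q,\dots,U_n^Q)$. For $x\in(K^\circ)^n$,*
$$|G_\alpha(x)|\le r^{-n}\sup\{|H(y)|:\ y\in K^n,\ \|y^Q-x\|\le r\}.$$

*Proof.* Treating one variable at a time, we may assume $n=1$. Reducing $H$ modulo $U^Q-x$ and expanding at infinity shows that $G_\alpha(x)$ is the sum of the finite residues of
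$$\frac{H(U)\,U^{Q-1-\alpha}}{U^Q-x}\,dU.$$
For each root $\zeta$ of $U^Q-x$, there is a unique radius $\rho\le1$ such that $U^Q-x$ has Gauss norm $r$ on the closed disc $D(\zeta,\rho)$. Any two of these discs are equal or disjoint.

The sum of the residues in $D(\zeta,\rho)$ is the coefficient of $(U-\zeta)^{-1}$ in the Laurent expansion on a thin annulus just outside the disc. By Cauchy's estimate, its absolute value is at most $\rho\,r^{-1}\sup_{D(\zeta,\rho)}|H|$. Sum over the discs. ∎

**Proposition 3.2.** *Let $F\in K^\circ[T]$ have degree at most $d$, where $d\ge1$. Let $m\ge2$ and $\gamma>0$. There are finitely many $G_j\in K[T]$ of degree at most $m$ such that, for all $x\in\mathbb D$,*
$$|F(x)|^{m/d}\le\max_j|G_j(x)|\le r^{-n}\max\big(|F|_{x,r}^{(m-1)/d},\gamma\big).\tag{3.1}$$

*Proof.* All terms are continuous and $K$-points are dense. So it suffices to treat $x\in(K^\circ)^n$.

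*Residue characteristic $p>0$.* Choose a power $q\ge d$ of $p$. Put $a=\lfloor mq/d\rfloor$ and $\theta=a/q$. Then $(m-1)/d\le\theta\le m/d$ and $\deg F^a\le mq$. Put $\lambda=0$ if $\operatorname{char}K=p$. Otherwise choose $\lambda\in K^\times$ with $|\lambda|\le\gamma$.

We claim that there are $Q\ge1$ and $H\in K^\circ[U]$ of degree at most $mQ$ with
$$\max(|H(y)|,|\lambda|)=\max(|F(y^Q)|^\theta,|\lambda|)\qquad(y\in(K^\circ)^n).\tag{3.2}$$
In characteristic $p$, take $Q=q$ and define $H$ by $H(U)^q=F(U^q)^a$. This is the Frobenius root construction used for test ideals in [BMS].

In mixed characteristic, $K$ is perfectoid. Let $\mathcal R=K\langle T_0^{1/p^\infty},\dots,T_n^{1/p^\infty}\rangle$. Scholze's approximation lemma [Sch, Lemma 6.5] gives the following:

> If $f\in\mathcal R^\circ$ is homogeneous and $c>0$, there is a homogeneous $g\in\mathcal R^{\flat\circ}$ of the same degree such that $\max(|f|,c)=\max(|g^\sharp|,c)$ at every point.

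Apply this to the homogenization of $F^a$ in degree $mq$, with $c=|\lambda|^q$. The element $(g^{1/q})^\sharp$ is a $q$-th root of $g^\sharp$. It is homogeneous of degree $m$, as one sees by using homogeneous lifts in the limit formula for $\sharp$. Discard its terms with coefficient of absolute value less than $|\lambda|$. The finitely many remaining exponents lie in $Q^{-1}\mathbf Z$ for a power $Q$ of $p$. Setting $T_0^{1/Q}=1$ and $T_i^{1/Q}=U_i$ gives $H$. This proves the claim.

Now decompose $H$ as in Lemma 3.1. Each $G_\alpha$ has degree at most $m$. Take as our family the $G_\alpha$ and the constant $\lambda$. Choosing $y$ with $y^Q=x$ gives $|H(y)|\le\max_\alpha|G_\alpha(x)|$, so (3.2) gives the first inequality of (3.1). Lemma 3.1 and (3.2) give the second. Both deductions use $|F|\le1$.

*Residue characteristic $0$.* In characteristic $p$ we obtained (3.1) with $\gamma=0$. We may replace the $G_j$ there by a basis of the $K^\circ$-module they generate, because finitely generated torsion-free modules over a valuation ring are free. So $\binom{n+m}{n}$ polynomials suffice.

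For fixed $n,d,m$, the assertion with this number of polynomials, with $\gamma=0$, and for all $F$, all $r$ and all $x\in(K^\circ)^n$, is a first-order sentence about valued fields: raise (3.1) to the power $d$. For every prime $p$, it holds in a complete algebraically closed nontrivially valued field of characteristic $p$. It therefore holds in a nonprincipal ultraproduct of these fields, which has residue characteristic $0$. The theory of algebraically closed nontrivially valued fields of residue characteristic $0$ is complete [Rob]. So the sentence holds in $K$. ∎

Call a real function $w$ on a subset of a Berkovich affine space *metrically continuous* if, for every $\varepsilon>0$, there is $\delta>0$ such that
$$\|x-y\|\le\delta\implies|w(x)-w(y)|\le\varepsilon$$
for all $\Omega$ and all $\Omega$-points $x,y$ of that subset.

A continuous function on a compact set is metrically continuous. Indeed, the set $\{|w(x)-w(y)|\ge\varepsilon\}$ is compact in the analytic product, and $\|x-y\|$ is positive on it. We need a partial converse.

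**Corollary 3.3.** *Let $w:\mathbb D\to\mathbf R$ be bounded and metrically continuous. Suppose $w$ is a supremum of functions $d^{-1}\log|F|+c$ with $\deg F\le d$, where $d$ may vary. Then $w$ is continuous.*

*Proof.* We may assume $-B\le w\le0$. Since $|K^\times|$ is dense, we may take all $c=0$. Then every $F$ in the family lies in $K^\circ[T]$.

Given $\varepsilon>0$, metric continuity gives one $r$ such that $|F|_{x,r}\le e^{d(w(x)+\varepsilon)}$ for all $x$ and all members of the family. Choose $m\ge2$ with $m\varepsilon\ge B+n\log(1/r)+\log2$. Proposition 3.2, with $\gamma=e^{-mB}$, gives for each $F$ polynomials $G_j$ of degree at most $m$ with
$$|F|^{m/d}\le\max_j|G_j|\le e^{m(w+2\varepsilon)}.$$
Give the space of polynomials of degree at most $m$ the norm $\|G\|=\sup_{\mathbb D}|G|e^{-mw}$. Choose a basis $(E_i)$ that is orthogonal up to a factor $2$, and put
$$w_m=m^{-1}\log\max_i\big(|E_i|/\|E_i\|\big).$$
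Expanding the $G_j$ in this basis gives $w_m\le w\le w_m+3\varepsilon$. So $w$ is a uniform limit of continuous functions. ∎

## 4. Ample bundles on smooth varieties

Let $X\subset\mathbf P^N$ be integral of dimension $n$, with affine cone $C=\operatorname{Spec}A$, where $A=K[z]/I$. Metrics on $\mathcal O(1)$ are functions on $C^{\rm an}\smallsetminus0$. Let $\Sigma=C^{\rm an}\cap\{\|z\|=1\}$.

**Proposition 4.1.** *If $X$ is smooth and $\phi$ is a continuous metric on $\mathcal O(1)$, then $P(\phi)$ is metrically continuous on $\Sigma$.*

*Proof.* **Step 1: formal translations on $C$.** Let $k=N-n$. Take $f=(f_1,\dots,f_k)$ in $I\cap K^\circ[z]$. Split the variables as $z=(z',z'')$, with $k$ variables in $z''$. Put $J=\partial f/\partial z''$ and $\Delta=\det J$, and suppose $\Delta\notin I$.

Since $C\smallsetminus0$ is smooth and $\Sigma$ is compact, there are finitely many such choices and a constant $0<\theta\le1$ such that, at each point of $\Sigma$, one of them has $|\Delta|\ge\theta$.

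For each choice, Taylor expansion gives
$$f(z'+\Delta^2S,\ z''+\Delta\eta)=f(z)+\Delta J\eta+\Delta^2\Theta(z,S,\eta).\tag{4.1}$$
Here $\Theta$ has coefficients in $K^\circ[z]$ and involves only monomials $S^\beta\eta^\gamma$ with $2|\beta|+|\gamma|\ge2$. Hence the equation
$$\eta=-\operatorname{adj}(J)\,\Theta(z,S,\eta)\tag{4.2}$$
can be solved recursively by a series $\eta=\sum_{\alpha\ne0}\eta_\alpha(z)S^\alpha$ with $\eta_\alpha\in K^\circ[z]^k$. If $c_0$ bounds the $z$-degree of the right side of (4.2), induction gives $\deg\eta_\alpha\le c_0(2|\alpha|-1)$.

Put $\Phi(z,S)=(z'+\Delta^2S,\ z''+\Delta\eta)$. There is then an integer $c$, valid for all our choices, such that for every polynomial $F$,
$$F(\Phi(z,S))=\sum_\alpha F_\alpha(z)S^\alpha,\qquad\deg F_\alpha\le\deg F+c|\alpha|.\tag{4.3}$$

By (4.1) and (4.2), $f(\Phi)=f(z)$. Since $\Delta\notin I$, the $f_i$ generate $I$ at the generic point of $C$, so $bI\subset(f)$ for some $b\notin I$. For $g\in I$ we get $b(\Phi)g(\Phi)=0$ in the domain $A[[S]]$, and thus $g(\Phi)=0$ there. So for $x\in\Sigma(\Omega)$ and $\|S\|<1$, we have $\Phi(x,S)\in\Sigma(\Omega)$ and $\|\Phi(x,S)-x\|\le\|S\|$.

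Conversely, let $x,y\in\Sigma(\Omega)$ with $|\Delta(x)|\ge\theta$ and $\|y-x\|<\theta^2$. Put $S=(y'-x')/\Delta(x)^2$. By (4.1), the vector $(y''-x'')/\Delta(x)$ solves (4.2), and it has norm less than $1$. The right side of (4.2) strictly decreases distances on the open unit ball, so such a solution is unique. Therefore
$$y=\Phi(x,S),\qquad\|S\|\le\theta^{-2}\|y-x\|.\tag{4.4}$$

**Step 2: the estimate.** Add a constant so that $0\le\phi\le B$ on $\Sigma$. Since $\log\|z\|$ is FS, $V=P(\phi)$ also satisfies $0\le V\le B$ on $\Sigma$.

If a polynomial $G$ of degree at most $D$ satisfies $|G|\le\Lambda e^{D\phi}$ on $\Sigma$, then
$$|G|\le\Lambda e^{DV}\quad\text{on }\Sigma.\tag{4.5}$$
Indeed, each homogeneous component $G_j$ satisfies the same hypothesis, by invariance under unit scalars. Apply the definition of $V$ to the forms $z_i^{D-j}G_j$.

Given $\varepsilon>0$, choose $r<1$ in $|K^\times|$ such that $\phi$ varies by at most $\varepsilon$ between points of $\Sigma$ at distance at most $r$. Let $F$ be homogeneous of degree $d$ with $\log|F|\le d\phi$. Cauchy's estimate on $\|S\|\le r$ gives $|F_\alpha|\le r^{-|\alpha|}e^{d(\phi+\varepsilon)}$ on $\Sigma$. Since $\phi\ge0$ there, (4.3) and (4.5) give
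$$|F_\alpha|\le r^{-|\alpha|}e^{d\varepsilon}e^{(d+c|\alpha|)V}\le e^{d(V+\varepsilon)}(e^{cB}/r)^{|\alpha|}.$$
If $\|y-x\|\le\theta^2re^{-cB}$, then (4.4) yields $|F(y)|\le e^{d(V(x)+\varepsilon)}$. Taking the supremum over $F$ gives $V(y)\le V(x)+\varepsilon$. ∎

Now let $X$ be integral but possibly singular. Choose a linear Noether normalization $R=K[T_0,\dots,T_n]\subset A$. It gives a finite map $\pi:C\to\mathbf A^{n+1}$, of some degree $\ell$, with $\pi^{-1}(0)=\{0\}$.

Let $\widetilde C$ be the spectrum of the finite $R$-algebra generated by the conjugates of $A$ in an algebraic closure of $\operatorname{Frac}R$. The embeddings of $A$, repeated according to the inseparable degree, give finite surjections $\iota_1,\dots,\iota_\ell:\widetilde C\to C$. If $b\in\widetilde C(\Omega)$ lies over $a\in\Omega^{n+1}$, then
$$\prod_j\Big(t-\sum_i\lambda_iz_i(\iota_jb)\Big)=\operatorname{Nm}\Big(t-\sum_i\lambda_iz_i\Big)(a),\tag{4.6}$$
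where $t$ and the $\lambda_i$ are indeterminates. The norm has coefficients in $R$ because $R$ is normal, and it is homogeneous in $(t,T)$. Thus the multiset $\{\iota_jb\}$ depends only on $a$ and scales with $a$. It contains every point of $\pi^{-1}(a)$, because $\iota_1$ is surjective.

For a metric $v$ on $\mathcal O_X(1)$, define a metric on $\mathcal O_{\mathbf P^n}(\ell)$ by
$$\pi_*v(a)=\sum_jv(\iota_jb).$$
This operation preserves continuity and upper semicontinuity. It commutes with directed suprema and infima.

**Lemma 4.2.** *If $v$ is FS, so is $\pi_*v$. If $v$ is metrically continuous on $\Sigma$, then $\pi_*v$ is metrically continuous on $\{\|a\|=1\}$.*

*Proof.* Let $v=\max_i(d^{-1}\log|F_i|+c_i)$; after taking powers, $F_i\in A_d$. Gauss norms are multiplicative. So $\exp(d\,\pi_*v(a))$ is the Gauss norm of $\operatorname{Nm}(\sum\lambda_iF_i)(a)$, with radius $e^{dc_i}$ in $\lambda_i$. The coefficients of this polynomial in $\lambda$ are forms of degree $d\ell$ in $a$. This proves the first claim.

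The preimage of $\{\|a\|=1\}$ lies in a shell $c^{-1}\le\|z\|\le c$, where $v$ is metrically continuous by homogeneity. So it suffices to match the multisets over nearby points $a,a'$ within a prescribed distance $\rho\le1$.

View (4.6) as a monic polynomial $p_a(t)$ over $\Omega(\lambda)$ with the Gauss absolute value. The distance between two roots is the distance between the corresponding points. On a closed disc of radius $\rho$ about a root, $p_a$ has Gauss norm at least $\rho^\ell$. On the same disc, $p_a-p_{a'}$ has Gauss norm at most $c'\|a-a'\|$, for a uniform constant $c'$. If $c'\|a-a'\|<\rho^\ell$, the two polynomials have equally many roots in each such disc. This gives the matching. ∎

**Theorem 4.3.** *If $X$ is smooth and $L$ is ample, then $P(\phi)$ is continuous for every continuous $\phi$.*

*Proof.* We may assume that $X$ is integral and $L=\mathcal O(1)$. By Proposition 4.1 and Lemma 4.2, the function $\ell^{-1}\pi_*P(\phi)$ satisfies the hypotheses of Corollary 3.3 on each polydisc $\{T_i=1,\ |T_j|\le1\}$. These polydiscs form a finite closed cover of $\mathbf P^{n,\rm an}$. So $\pi_*P(\phi)$ is continuous.

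As $\psi$ increases through the FS metrics below $\phi$, Dini's lemma shows that $\pi_*\psi\to\pi_*P(\phi)$ uniformly. Finally,
$$0\le P(\phi)-\psi\le\big(\pi_*P(\phi)-\pi_*\psi\big)\circ\pi,$$
because the right side is a sum of nonnegative terms, one of which is the middle term. So $\psi\to P(\phi)$ uniformly. ∎

## 5. Three lemmas on hulls

Let $E\subset\mathbb A$ be compact. Its hull is the intersection of a downward directed family of Weierstrass domains $W$ in a large polydisc. Hence a closed set disjoint from $\widehat E$ is disjoint from one such $W$. Polynomials are dense in $\mathcal O(W)$.

**Lemma 5.1 (extension).** *Let $F,h$ be polynomials and $c>0$, with $|F|<c$ on $\widehat E\cap\{h=0\}$. There are $k\ge1$ and a polynomial $F'\equiv F^k\pmod h$ with $|F'|<c^k$ on $\widehat E$.*

*Proof.* Choose $W\supset\widehat E$ with $|F|<c$ on $W\cap\{h=0\}$. The spectral radius of $F$ in $\mathcal O(W)/(h)$ is less than $c$. So $\|F^k+ha\|<c^k$ for some $k$ and some $a\in\mathcal O(W)$. Approximate $a$ by a polynomial. ∎

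**Lemma 5.2 (Rossi's local maximum principle; compare [Wu]).** *Let $U$ be open and disjoint from $E$, let $x\in U\cap\widehat E$, and let $G$ be a polynomial. Then $|G(x)|\le\max_{\partial U\cap\widehat E}|G|$, where an empty maximum is $0$.*

*Proof.* Otherwise, choose $c$ strictly between the two sides. Choose $W\supset\widehat E$ disjoint from $\partial U\cap\{|G|\ge c\}$. Then $U\cap W'$ is open and closed in the Laurent domain $W'=W\cap\{|G|\ge c\}$. Its indicator function $\chi$ is analytic on $W'$, so
$$\chi=\sum_{j\ge0}a_jG^{-j},\qquad a_j\in\mathcal O(W),\quad\sup_W|a_j|\le Bc^j,$$
for some constant $B$.

Put $G_k=\sum_{j\le k}a_jG^{k-j}\in\mathcal O(W)$. Then $|G_k|\le Bc^k$ where $|G|\le c$, and $|G_k-\chi G^k|\le Bc^k$ on $W'$. Thus $|G_k|\le Bc^k$ on $E$. For large $k$, however, $|G_k(x)|=|G(x)|^k>Bc^k$. Approximating $G_k$ by a polynomial contradicts $x\in\widehat E$. ∎

Let $\mathcal C$ be the set of finite maxima of functions $a\log|F|+c$ on $\mathbb A$, where $a\in\mathbf Q_{>0}$, $F\in K[z]$ and $c\in\mathbf R$. It contains the constants and is stable under sums. The next lemma is a form of Bauer's maximum principle.

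**Lemma 5.3 (peak points).** *Let $T\subset\mathbb A$ be compact. Let $u\not\equiv-\infty$ be the infimum of a downward directed family in $\mathcal C|_T$. Then $u$ attains its maximum at a point $x$ with the following property. For every open $U\ni x$ and all $\varepsilon,\Lambda>0$, some $f\in\mathcal C$ satisfies*
$$f(x)\ge0,\qquad f\le\varepsilon\text{ on }T,\qquad f\le-\Lambda\text{ on }T\smallsetminus U.$$

*Proof.* Call a nonempty closed set $S\subset T$ a *peak set* if it has the stated property with $S$ in place of $x$. The set $T$ is a peak set. By compactness, so is the intersection of a chain of peak sets.

Let $S$ be a peak set. Let $v$ be the infimum of a downward directed family in $\mathcal C|_T$, with $\max_Sv=0$. We claim that $S'=S\cap\{v=0\}$ is a peak set.

Given $U\supset S'$ and $\varepsilon,\Lambda$, multiply $v$ by a large integer so that $v<-\Lambda$ on $S\smallsetminus U$. Dini's lemma gives $g\in\mathcal C$ with $g\ge v$ on $T$, $g<\varepsilon$ on $S$, and $g<-\Lambda$ on $S\smallsetminus U$. The open set
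$$U'=\{g<\varepsilon\}\cap\big(U\cup\{g<-\Lambda\}\big)$$
contains $S$. Choose $f\in\mathcal C$ with $f\ge0$ on $S$, $f\le\varepsilon$ on $T$, and $f\le-\Lambda-\max_Tg$ on $T\smallsetminus U'$. Then $f+g$ is at least $0$ on $S'$, at most $2\varepsilon$ on $T$, and at most $\varepsilon-\Lambda$ on $T\smallsetminus U$. This proves the claim.

In particular, the set where $u$ is maximal is a peak set. By Zorn's lemma it contains a minimal peak set. By the claim, every $|F|$ is constant on that minimal set, so it is a single point. ∎

## 6. Descent of plurisubharmonicity

Let $K$ again be arbitrary, and let $L$ be semiample on a projective $K$-scheme $X$. Call a bounded metric $u$ on $L$ *weakly psh* if there are

- a surjective morphism $\mu:Y\to X$ with $Y$ projective,
- an ample line bundle $M$ on $Y$ with a continuous metric $\chi$, and
- continuous metrics $u_k$ on $\mu^*L$ decreasing to $\mu^*u$,

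such that each $ku_k+\chi$ is a uniform limit of FS metrics on $k\mu^*L+M$. Such a $u$ is usc. The notion is preserved by ground field extension and by restriction to closed subschemes.

**Lemma 6.1.** *Let $W$ be an $\Omega$-affinoid space, and let $\gamma_1,\dots,\gamma_\ell:W\to(\mu^*L^\vee\smallsetminus0)_\Omega^{\rm an}$ be morphisms. Then $\sum_j(\mu^*u)\circ\gamma_j$ attains its maximum on the Shilov boundary of $W$.*

*Proof.* Choose finitely many generators $\sigma$ of the pullback of $M^\vee$ by $\gamma_j$. Then $\chi_j=\max_\sigma\chi(\sigma)$ is a bounded function on $W$. The function $\sum_j(u_k\circ\gamma_j+\chi_j/k)$ is a uniform limit of finite maxima of functions $a\log|g|+c$, with $a>0$ and $g\in\mathcal O(W)$. So it attains its maximum on the Shilov boundary, which is finite. Let $k\to\infty$. ∎

We will use the following *disc construction*. Let $b$ be an $\Omega$-point of an integral $\Omega$-variety, and let $g$ be a nonzero regular function. Normalizing a suitable curve through $b$ gives an analytic map $\gamma$ from a closed disc, with $\gamma(0)=b$ and $g\circ\gamma\not\equiv0$. Let $\eta_r$ be the Gauss point of the subdisc of radius $r$, which is its Shilov boundary. Then $g(\gamma(\eta_r))\ne0$, and $\gamma(\eta_r)\to b$ as $r\to0$.

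**Theorem 6.2.** *Every weakly psh metric is psh.*

*Proof.* By (2.1) and Lemma 2.1, we may assume that $K$ is algebraically closed and nontrivially valued.

**Step 1: reduction to $X\subset\mathbf P^N$.** Take $\kappa$ as in Section 2. We show that $u$ is constant on the fibre of $L^\vee\to\mathbf A^{N+1}$ over any nonzero $\Omega$-point. Such a fibre is projective and connected. Each irreducible curve in it is dominated by a smooth projective curve $\Gamma$ mapping to $\mu^*L^\vee\smallsetminus0$. It suffices to show that the pullback $v$ of $u$ is constant on $\Gamma(\Omega)$.

Given $y_1\ne y_2$ in $\Gamma(\Omega)$, choose a nonconstant rational function $g$ whose only pole is $y_2$. For large $\rho$, Lemma 6.1 on the affinoid $\{|g|\le\rho\}$ gives $v(y_1)\le\max_{|g|=\rho}v$. Let $\rho\to\infty$. Upper semicontinuity gives $v(y_1)\le v(y_2)$, and symmetry gives equality.

So $u$ descends to a metric on $\mathcal O(1)$ over $\kappa(X)$, which is weakly psh via $\kappa\circ\mu$. We may thus assume that $X\subset\mathbf P^N$ is reduced and nonempty, and that $L=\mathcal O(1)$. By Noetherian induction, we may assume that $u$ is psh on every proper closed subset of $X$.

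Let $C$ be the cone over $X$, and extend metrics by $-\infty$ at the origin. Fix an irreducible component $X_1$ of $X$, with cone $C_1=\operatorname{Spec}A_1$.

**Step 2: a generic inequality.** *There is a form $h$ of positive degree, nonzero on $X_1$ and zero on the other components, such that*
$$u\le P(\phi)\text{ on }\{h\ne0\}\quad\text{for every continuous }\phi>u.\tag{6.1}$$

Choose an integral closed subscheme $Y_1\subset Y$ that maps onto $X_1$ and is generically finite over it. Since $\mu^*L$ is big on $Y_1$, there is a nonzero $s\in H^0(Y_1,k_0\mu^*L-M)$ for some $k_0\ge1$. The ring $A'=\bigoplus_{d\ge0}H^0(Y_1,d\mu^*L)$ is finite over $A_1$. Choose homogeneous $b_i\in A'$ forming a basis over $\operatorname{Frac}A_1$. Now choose $h$, nonzero on $X_1$, that vanishes on the other components and on $\mu(\{s=0\})$, and satisfies $hA'\subset\bigoplus A_1b_i$. Let $\delta=\deg h>0$.

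Let $P_1$ be the envelope of $\mu^*\phi$ on $Y_1$. Choose $c_1$ with $\chi+\log|s|-c_1\le k_0\mu^*\phi$. By Dini's lemma, $u_k<\mu^*\phi$ for large $k$. Approximating $ku_k+\chi$ from below by FS metrics then gives
$$ku_k+\chi+\log|s|-c_1\le(k+k_0)P_1.$$
Divide by $k$ and let $k\to\infty$. We get $\mu^*u\le P_1$ where $s\ne0$.

It remains to show that $P_1\le\mu^*P(\phi)$ where $h\ne0$. Let $F\in A'_d$ satisfy $\log|F|\le d\mu^*\phi$, and scale $h$ so that $\log|h|\le\delta\phi$. Multiplication by $hF$ has a matrix over $A_1$ in the basis $(b_i)$. So the $i$-th coefficient of the characteristic polynomial of $h^2F$ lifts to a form $g_i$ of degree $i(d+2\delta)$ that is divisible by $h$.

At a point $z\in C(\Omega)$ with $h(z)\ne0$, the roots of this polynomial are the values of $h^2F$ above $z$. Their largest absolute value is $\max_i|g_i(z)|^{1/i}$. Hence $\log|g_i|\le i(d+2\delta)\phi$ on all of $C^{\rm an}$. The same bound therefore holds with $P(\phi)$ in place of $\phi$. It follows that
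$$\log|h^2F|\le(d+2\delta)\,\mu^*P(\phi).$$
Apply this to $F^j$, divide by $j$, and let $j\to\infty$. We get $\log|F|\le d\mu^*P(\phi)$ where $h\neq0$. This proves (6.1).

**Step 3: the norm of $u$ is psh.** Let $\pi:C_1\to\mathbf A^{n+1}$ and $\iota_j:\widetilde C\to C_1$ be as in Section 4. Put $w=\pi_*(u|_{X_1})$.

Let $\phi'>w$ be a continuous metric. The metric $u$ is the directed infimum of the continuous $\phi>u$. So Dini's lemma gives such a $\phi$ with $\pi_*\phi<\phi'$. Lemma 4.2 gives $\pi_*P(\phi)\le P(\phi')$. By (6.1),
$$w\le P(\phi')\quad\text{on }\{\operatorname{Nm}h\ne0\}.$$

Let $a\ne0$ be any point. Pull back $\mu$ along each $\iota_j$, and form the fibre product of these pullbacks over the part of $\widetilde C$ above $\mathbf A^{n+1}\smallsetminus0$. This fibre product is proper and surjective over that part, so one of its irreducible components is too. On this component every $\iota_j$ lifts to $\mu^*L^\vee\smallsetminus0$.

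Apply the disc construction to $\operatorname{Nm}h$ on this component, at an $\Omega$-point above $a$. Let $a_r\in\mathbf A^{n+1,\rm an}$ be the image of $\eta_r$. Lemma 6.1 gives
$$w(a)\le w(a_r)\le P(\phi')(a_r).$$
By Theorem 4.3 for $\mathbf P^n$, the right side tends to $P(\phi')(a)$. So $w\le P(\phi')$ everywhere, and $w$ is psh by (2.1).

**Step 4: conclusion.** Let $\phi>u$ be continuous and put $E=E_\phi$. Note that $\widehat E\subset C^{\rm an}$. By (2.1) and Lemma 2.1, it suffices to show that $u\le0$ on $\widehat E$. Suppose instead that $\tau=\max_{\widehat E}u>0$.

Put $T=\widehat E\cap\{h=0\}$. By (6.1), $u\le0$ on $\widehat E\smallsetminus T$. By the induction hypothesis for $X\cap\{h=0\}$, Lemma 5.3 applies to $u|_T$. Let $x\in T$ be the point it provides. Then $u(x)=\tau$, so $x\notin E$.

We claim that there are a downward directed infimum $v$ of functions in $\mathcal C$, and an open set $U\ni x$ disjoint from $E$, such that
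$$v(x)=0,\qquad v\le-\tau/2\ \text{ on }\ \overline U\cap(\widehat E\smallsetminus T).\tag{6.2}$$
We have $\widehat E\smallsetminus T\subset C_1^{\rm an}$. So if $x\notin C_1^{\rm an}$, we can take $v=0$ and $U$ small.

Otherwise, extend $\pi$ linearly to $\mathbb A$ and put $v=w\circ\pi-w(\pi x)$. This has the required form by Step 3. Let $y_i\to x$ be a net in $\widehat E\smallsetminus T$, and choose $b_i\in\widetilde C^{\rm an}$ with $\iota_1b_i=y_i$. By properness, after passing to a subnet, $b_i\to b$ with $\iota_1b=x$. In the sum $w(\pi y_i)=\sum_ju(\iota_jb_i)$, the first term is at most $0=u(\iota_1b)-\tau$. Each other term has upper limit at most $u(\iota_jb)$. So $\limsup v(y_i)\le-\tau$ along this subnet. As the net was arbitrary, (6.2) holds for small $U$.

Apply the peak property of $x$ with this $U$, with $\varepsilon=\tau/8$, and with $\Lambda>\max_{\widehat E}v$. The resulting function is a finite maximum. Keep one term $a\log|F|+c$ that is nonnegative at $x$. By Lemma 5.1, there is a function $f=a'\log|F'|+c$ that agrees with this term on $T$ and is at most $\tau/4$ on $\widehat E$. Then
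$$(f+v)(x)\ge0,\qquad f+v<0\ \text{ on }\ \partial U\cap\widehat E.$$
The second inequality follows from the choice of $\Lambda$ at points of $T$, and from (6.2) at the other points.

By Dini's lemma, both inequalities persist when $v$ is replaced by a suitable $v'\ge v$ in $\mathcal C$. They persist again if we keep only a term of $v'$ that is largest at $x$. Clearing denominators gives a polynomial $G$ with $|G(x)|>\max_{\partial U\cap\widehat E}|G|$. This contradicts Lemma 5.2. ∎

## 7. Proof of Theorem A

### Part (1)

**(a) $X$ smooth, $K$ algebraically closed and nontrivially valued.** Choose an ample $M$ with an FS metric $\chi$, and put
$$u_k=\frac{P(k\phi+\chi)-\chi}{k}.$$
Since $kL+M$ is ample, Theorem 4.3 shows that $ku_k+\chi$ is a uniform limit of FS metrics. The definition of the envelope gives $P(\phi)\le u_k\le\phi$ and
$$kP\big((k+1)\phi+\chi\big)+\chi\le(k+1)P(k\phi+\chi).$$
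The last inequality says that $u_{k+1}\le u_k$. So $u=\lim u_k$ is weakly psh, and hence psh by Theorem 6.2. Since $P(\phi)\le u\le\phi$, we get $u=P(\phi)$. Thus $P(\phi)$ is both upper and lower semicontinuous.

**(b) $X$ normal, with the same $K$.** We may assume that $X$ is integral. By de Jong [dJ, Theorem 4.1], there is a generically finite surjection $\mu:Y\to X$ with $Y$ integral, smooth and projective. By (a), it suffices to show that $P(\mu^*\phi)=\mu^*P(\phi)$. The inequality $\ge$ is clear.

Let $F\in H^0(Y,d\mu^*L)$ satisfy $\log|F|\le d\mu^*\phi$. Since $X$ is normal, the characteristic polynomial of $F$ for $K(Y)/K(X)$ has coefficients $g_i\in H^0(X,idL)$. The bound $\log|g_i|\le id\phi$ holds over the dense open set where $\mu$ is finite and flat, and hence everywhere by continuity. Since $F$ satisfies its characteristic polynomial,
$$\log|F|\le\max_i i^{-1}\mu^*\log|g_i|\le d\mu^*P(\phi).$$
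This gives the other inequality.

**(c) Over any $K$: if $\nu^{\rm an}$ is bijective and $P(\nu^*\phi)$ is continuous, then so is $P(\phi)$.** The map $\nu^{\rm an}$ is a homeomorphism. So $P(\nu^*\phi)=\nu^*u$ for a continuous metric $u$ with $P(\phi)\le u\le\phi$. Taking $Y=X^\nu$, $u_k=\nu^*u$ and $\chi$ an FS metric shows that $u$ is weakly psh. By Theorem 6.2, $u=P(\phi)$.

**(d) The general case.** By (c), we may assume that $X$ is normal. Then $X_\Omega$ is geometrically unibranch [EGA, §6.15]. Its normalization is therefore finite, radicial and surjective, and induces a bijection of Berkovich spaces. By (b) and (c), envelopes on $X_\Omega$ are continuous. By Lemma 2.1, so are envelopes on $X$. ∎

### Part (2)

Let $L$ be ample, and suppose that all envelopes of continuous metrics on $L$ are continuous. Sections of high powers of $L$ lift from $X_{\rm red}$, so we may assume that $X$ is reduced. Choose a section $h$ of a power of $L$ that lies in the conductor of $\nu$ and is nonzero on every component. Then $\nu$ is an isomorphism over $\{h\ne0\}$.

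Let $\psi$ be an FS metric on $\nu^*L$. Its maximum along the fibres of $\nu$ is a bounded usc metric $\bar\psi$ on $L$. Let $\phi\ge\bar\psi$ be continuous. For each section $s$ occurring in $\psi$, the sections $hs^j$ descend to $X$. Letting $j\to\infty$ gives $\psi\le\nu^*P(\phi)$ where $h\ne0$. Since $P(\phi)$ is continuous, this holds everywhere.

Let $\xi_1,\xi_2\in(\nu^*L^\vee\smallsetminus0)^{\rm an}$ have the same image under $\nu$. Apply the disc construction to $h$, on a component through an $\Omega$-point above $\xi_1$. The maximum principle on discs gives
$$\psi(\xi_2)\le P(\phi)(\nu\xi_1)\le P(\phi)(\nu\gamma(\eta_r))\le\phi(\nu\gamma(\eta_r)).$$
The infimum of the right side over $\phi$ is $\bar\psi(\nu\gamma(\eta_r))$. This equals $\psi(\gamma(\eta_r))$, because $h(\gamma(\eta_r))\ne0$. Letting $r\to0$ gives $\psi(\xi_2)\le\psi(\xi_1)$, and symmetry gives equality.

So differences of FS metrics on $\nu^*L$ are constant on the fibres of $\nu^{\rm an}$. Since $\nu^*L$ is ample, these differences separate the points of $X^{\nu,\rm an}$. Hence the surjection $\nu^{\rm an}$ is injective. ∎
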